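\documentclass[conference,letterpaper]{IEEEtran}

\usepackage[T1]{fontenc}
\usepackage{cite,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\KL}{D_{\mathsf{KL}}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\cell}{\mathsf{cell}}
\newcommand{\Poi}{\mathsf{Poi}}

\begin{document}

\title{The Optimal Quantum Time-Space Tradeoff for Sorting via an Information Bottleneck}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many queries a quantum algorithm with $S$ qubits of memory needs in order to sort $n$ numbers. The lower bound $T^2S=\Omega(n^3)$ has been known since 2004 for algorithms that print each rank at a time fixed in advance. We prove it for all algorithms, including those that use the input to decide which ranks to print and when. The bound still holds when $S$ is replaced by the average amount of information that the memory carries about the input. We also give an algorithm with $T^2S=O(n^3)$, which removes the logarithmic factors from the known upper bound. Thus the optimal tradeoff is $T=\Theta(n^{3/2}/\sqrt{S})$ for every $S$ between $C\log^4 n$ and $n/\log^2 n$, where $C$ is a constant.
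\end{abstract}

\section{Introduction}

Time-space lower bounds for problems with long outputs usually follow a recipe of Borodin and Cook \cite{BC82}: (1) Cut the computation into short segments, which between them have to produce all of the outputs; (2) Show that a short segment produces few correct outputs, even with the help of the memory that it inherits.

Step (1) is a counting argument. Step (2) depends on the problem, and it is much harder for quantum algorithms than for classical ones. This is already so for sorting, the problem for which the recipe was invented.

\Para{Sorting with bounded memory.} An algorithm has query access to $n$ numbers, keeps $S$ bits of memory, and prints each number with its rank on a write-only tape. Classically, the number $T$ of queries satisfies $TS=\Omega(n^2)$ \cite{Beame91}, and this is tight \cite{PR98}. Quantum search does better: Klauck \cite{Klauck03} gave an algorithm with $T^2S=O(n^3\log^3 n)$.

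\Para{The order of the outputs.} An algorithm is \emph{output-oblivious} if the time at which it prints each rank does not depend on the input. For such an algorithm we know in Step (2) which ranks a segment must produce, and we can design an input that makes exactly these ranks hard. A general algorithm may print whichever ranks turn out to be cheap. They may be spread out, packed together, or clustered on many scales at once, and a single input distribution has to defeat all of these choices. The classical lower bound allows this freedom.

\Para{Known bounds.} Klauck, \v{S}palek and de Wolf \cite{KSW07} proved that $T^2S=\Omega(n^3)$ for output-oblivious quantum algorithms, and Hamoudi and Magniez \cite{HM23} later simplified the proof. Under the same restriction, Beame and Kornerup \cite{BK23} showed that the memory summed over all time steps is $\Omega(n^3/T)$.

For general quantum algorithms, no non-trivial tradeoff was known until the recent work of Beame, Holman and Kornerup \cite{BHK26}, which is the closest to ours. They brought the noise operator to this problem and obtained $T=\widetilde{\Omega}(n^{4/3}/S^{1/3})$.\footnote{The form of this bound is quoted from memory. None of our proofs uses it.} This leaves a polynomial gap to the upper bound $\widetilde{O}(n^{3/2}/\sqrt{S})$.

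\Para{Our contributions.} We prove that $T^2S=\Omega(n^3)$ for all quantum algorithms, and we give an algorithm that matches this bound up to a constant factor. Our lower bound charges an algorithm only for the mutual information between its memory and its input, summed over time. It therefore also removes the restriction from the bound of \cite{BK23}.

Our way of charging for memory adapts the approach of Shahaf, Ordentlich and Segev \cite{SOS20} to the streaming switching lemma. They compare the real process with a memoryless one and bound the KL divergence between the two by mutual information terms. They then control each term by an information-bottleneck inequality, and add up the terms to get a bound on accumulated memory. We use a similar comparison and summation for the segments of a sorting algorithm. The bottleneck inequality that we need is new. It says that a segment with $t$ queries, whose memory carries $I$ nats about the input, finds only $O(I+t^2/n+1)$ well-separated ranks on average.

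To prove it we perturb the input with noise, as in \cite{BHK26}, but we let the noise depend on what the segment prints. Between two printed values that are about $L$ ranks apart, we use noise of rate $L^{-1/2}$. With this rate, every gap contributes the same amount to the query cost of noticing the noise, whatever its length. The chance that the claimed count in the gap survives the noise is $O(L^{-1/4})$, and this gain is enough to pay for the algorithm's freedom to choose $L$.

\section{Setup and Main Results}

\Para{Notation.} Logarithms are natural. Functions on $[N]$ and on $[N]^n$ carry the inner product given by the uniform distribution. For a function $w$ on $[N]$ we write $\overline{w}$ for its mean and $\|w\|_2^2$ for the mean of $|w|^2$. For a classical variable $X$ and a quantum register $\Sigma$, the mutual information $I(X;\Sigma)$ is the relative entropy between their joint state and the product of its marginals.

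We use three standard facts (see, e.g., \cite{Wilde}). Relative entropy does not increase under quantum channels. If $\Sigma$ consists of $s$ qubits then $I(X;\Sigma)\le s\log 2$. Finally, for distributions $P,Q$ and a real function $Z$ on a finite set,
\begin{equation}\label{eq:DV}
\E_P[Z]\le \KL(P\|Q)+\log \E_Q[e^Z].
\end{equation}

\Para{Setup.} A query to $x\in[N]^n$ is the unitary $|j,a\rangle\mapsto|j,a+x_j \bmod N\rangle$. An algorithm $\mathcal{A}$ with $T\ge1$ queries runs as follows:
\begin{itemize}
\item An operation $\Phi_0$ prepares the memory $\Sigma_0$.
\item For $i=1,\dots,T$, a query is applied to two registers of $\Sigma_{i-1}$, and then an operation $\Phi_i$ produces $\Sigma_i$.
\end{itemize}
Each $\Phi_i$ is an arbitrary finite-dimensional quantum instrument that does not depend on $x$. It may measure, discard and add qubits, and it may print any set of pairs $(r,v)\in[n]\times[N]$. Printed pairs cannot be read or erased. We say that $\mathcal{A}$ \emph{sorts} $x$ if the set of printed pairs is $\{(r,x_{(r)}):r\in[n]\}$, where $x_{(r)}$ is the $r$th smallest entry. Nothing is assumed about the order or the timing of the outputs.

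The algorithm is $(s_0,\dots,s_{T-1})$-memory-bounded if each $\Sigma_i$ consists of $s_i\geq1$ qubits, counting classical bits and the query registers. It is $S$-memory-bounded if $s_i\le S$ for all $i$. Time always means the number of queries.

\Para{Main results.} Our lower bound holds for a uniformly random input.

\medskip
\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$, all $N\ge n^2$ and all $\delta\ge n^{-1/2}$. Let $X$ be uniform in $[N]^n$, and let $\mathcal{A}$ make $T$ queries. Suppose that with probability at least $\delta$ the entries of $X$ are distinct and $\mathcal{A}$ sorts $X$. Then
\[
T\cdot\sum_{i=0}^{T-1}\bigl(1+I(X;\Sigma_i)\bigr)\ \ge\ c\,\delta^2n^3 .
\]
\end{theorem}
\medskip

Since $N\ge n^2$, the entries of $X$ are distinct with probability at least $1/2$. Together with $1+I(X;\Sigma_i)\le 2s_i$, this gives the tradeoff.

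\medskip
\begin{corollary}\label{cor:main}
Let $N\ge n^2$. If an $(s_0,\dots,s_{T-1})$-memory-bounded algorithm sorts every $x\in[N]^n$ with probability at least $2/3$, then $T\cdot\sum_i s_i=\Omega(n^3)$. In particular, $T^2S=\Omega(n^3)$ for every $S$-memory-bounded algorithm of this kind.
\end{corollary}
\medskip

Our second theorem shows that this is optimal.

\medskip
\begin{theorem}\label{thm:tight}
Let $N\le n^{O(1)}$. There is a constant $C$ such that, whenever $C\log^4 n\le S\le n/\log^2 n$, some $S$-memory-bounded algorithm with $O(n^{3/2}/\sqrt{S})$ queries sorts every $x\in[N]^n$ with probability at least $2/3$.
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

We first show, by induction on the queries, that a short computation is insensitive to any fixed weighted noise with small weights. We then choose the weights according to the output and derive the bottleneck inequality. Summing it over the segments of $\mathcal{A}$ gives the theorem.

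\subsection{An Induction over the Queries}

For a weight function $w:[N]\to[0,1/16]$, define an operator $R_w$ on functions on $[N]$ by
\begin{equation}\label{eq:R}
(R_wf)(y)=(1-w(y)-\overline{w})f(y)+w(y)\overline{f}+\overline{wf}.
\end{equation}
It describes a random move from $y$. With probability $w(y)$ we jump to a uniform element. With probability $\overline{w}$ we jump to an element drawn in proportion to $w$. Otherwise we stay. We show in Section \ref{sec:facts} that $R_w$ is a symmetric stochastic matrix with spectrum in $[7/8,1]$. Let $\R_w=R_w^{\otimes n}$, which moves all $n$ entries independently.

Consider an algorithm with $t$ queries and no bound on its memory, whose initial state does not depend on the input. By purification we may assume that it applies unitaries on a space $\mathcal{H}$ between queries and ends with a projective measurement. We regard its state, as a function of the input, as a unit vector in $\mathcal{H}\otimes L_2([N]^n)$. The operator $\R_w$ acts on the second factor. The following estimate is in the spirit of the multiplicative adversary and recording methods \cite{Spalek08,Zhandry19,HM23}.

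\medskip
\begin{lemma}\label{lem:induction}
The state $\Psi$ of such an algorithm just before its measurement satisfies, for every $w:[N]\to[0,1/16]$,
\[
\langle\Psi,\R_w^{-8}\Psi\rangle\le\exp(64\,t\,\|w\|_2).
\]
\end{lemma}

\begin{proof}
We track the norm of $\R_w^{-4}$ applied to the current state. Initially the state is a constant function, which $\R_w$ fixes, so the norm is $1$. Unitaries on $\mathcal{H}$ commute with $\R_w$ and do not change the norm. A query $O$ multiplies the norm by at most $\|\R_w^{-4}O\R_w^{4}\|$.

Write $O=\sum_j|j\rangle\langle j|\otimes O_j$, where $O_j$ adds $x_j$ to the answer register. Then $O_j$ commutes with the noise on all entries except the $j$th. Hence $\R_w^{-4}O\R_w^4$ is block diagonal, with blocks
\[
R^{-4}O_jR^4=O_j+R^{-4}[O_j,R^4],
\]
where $R$ denotes $R_w$ acting on the $j$th entry.

Let $E$ be the projection onto the constant functions of this entry, and let $W$ be multiplication by $w(x_j)$. By \eqref{eq:R},
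\[
R=(1-\overline{w})I-W+WE+EW .
\]
The first two terms commute with $O_j$, and $\|WE\|=\|EW\|=\|w\|_2$. So $\|[O_j,R]\|\le4\|w\|_2$, and since $\|R\|\le1$ we get $\|[O_j,R^4]\|\le16\|w\|_2$. Also $\|R^{-4}\|\le(8/7)^4<2$. Each query therefore multiplies the norm by at most $1+32\|w\|_2$. After $t$ queries, $\|\R_w^{-4}\Psi\|^2\le\exp(64t\|w\|_2)$.
\end{proof}

\subsection{A Bottleneck Inequality for Ranks}

Fix $\gamma=2^{20}$ and $b=\lceil\gamma N/n\rceil$. We cut $[N]$ into consecutive \emph{cells} of $b$ values, and we write $\cell(v)=\lceil v/b\rceil$. A full cell contains on average $\mu=nb/N$ entries of $X$, where $\gamma\le\mu\le\gamma+1$. We use the following terms.
\begin{itemize}
\item A \emph{guess} of length $k$ is a list $g$ of pairs $(r_1,v_1),\dots,(r_k,v_k)$ such that, with $v_0=0$, for all $i\in[k]$ we have $v_i\le N/2$ and
\[
d_i:=\cell(v_i)-\cell(v_{i-1})-1\ge1 .
\]
\item The \emph{shape} of $g$ is $d=(d_1,\dots,d_k)$. Its $i$th \emph{gap} $G_i$ is the union of the $d_i$ cells strictly between those of $v_{i-1}$ and $v_i$. The gaps depend only on the shape.
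\item An input is \emph{balanced} if at least $n/4$ of its entries exceed $N/2$.
\item The guess is \emph{correct} for $x$ if $x$ is balanced and $|\{j:x_j\le v_i\}|=r_i$ for all $i\in[k]$. We let $\mathbf{1}_g$ be multiplication by the indicator of this event.
\end{itemize}
For a shape $d$, let $w_d$ equal $(\mu d_i)^{-1/2}$ on $G_i$ and $0$ outside the gaps, and write $\R_d=\R_{w_d}$. Then $w_d\le\gamma^{-1/2}\le1/16$. A uniform element lies in $G_i$ with probability $\mu d_i/n$, so
\begin{equation}\label{eq:norm}
\|w_d\|_2^2=k/n
\end{equation}
for every shape of length $k$. This noise is likely to spoil a correct guess.

\medskip
\begin{lemma}\label{lem:spoil}
For every guess $g$ with shape $d$ and length $k\geq 1$,
\[
\|\mathbf{1}_g\R_d\mathbf{1}_g\|\le\rho(d):=3\prod_{i=1}^k2(\mu d_i)^{-1/4}.
\]
\end{lemma}

\begin{proof}
The matrix $\mathbf{1}_g\R_d\mathbf{1}_g$ is symmetric and non-negative, so its norm is at most its largest row sum. We thus fix an input $x$ for which $g$ is correct, and bound the probability that $g$ remains correct after the noise.

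Let $J$ be the set of positions $j$ with $x_j>N/2$, so that $n':=|J|\ge n/4$. For these positions $w_d(x_j)=0$. Each of them therefore moves into $G_i$ with probability
\[
p_i=\frac{\mu d_i}{n}\,(\mu d_i)^{-1/2}=\frac{\sqrt{\mu d_i}}{n},
\]
and otherwise keeps its value, which happens with probability $p_0=1-\overline{w_d}\ge15/16$.

Condition on the new values outside $J$. The gap $G_i$ lies between $v_{i-1}$ and $v_i$, and values that are kept exceed $v_k$. So for $g$ to remain correct, the number of positions of $J$ that move into $G_i$ must equal one specific integer, for each $i$. These numbers have a multinomial distribution. By \eqref{eq:multi} in Section \ref{sec:facts}, the probability is at most
\[
\frac{e}{\sqrt{p_0}}\prod_{i=1}^k(n'p_i)^{-1/2}\le3\prod_{i=1}^k2(\mu d_i)^{-1/4},
\]
as claimed.
\end{proof}

The main step combines the two lemmas. The algorithm chooses the shape, and hence the noise, after making its queries.

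\medskip
\begin{lemma}\label{lem:guess}
Let an algorithm make $t$ queries to $X$, starting from a state that does not depend on $X$, and then output a guess. For every $k\ge1$, the probability that the guess has length $k$ and is correct for $X$ is at most $3\exp(32t^2/n-3k/2)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Lemma \ref{lem:induction}, and let $\Psi_g$ be its projection onto the outcome $g$. All sums below range over guesses and shapes of length $k$, and $d(g)$ is the shape of $g$. The probability in question is $p=\sum_g\|\mathbf{1}_g\Psi_g\|^2$.

Fix $g$, let $d=d(g)$, and put $a_g=\langle\Psi_g,\R_d^{-8}\Psi_g\rangle$. By Lemma \ref{lem:spoil}, $\|\mathbf{1}_g\R_d^{1/2}\|^2\le\rho(d)$. Writing $\Psi_g=\R_d^{1/2}\R_d^{-1/2}\Psi_g$, we get
\begin{align*}
\|\mathbf{1}_g\Psi_g\|^2&\le\rho(d)\,\langle\Psi_g,\R_d^{-1}\Psi_g\rangle\\
&\le\rho(d)\,\bigl(\|\Psi_g\|^2\bigr)^{7/8}a_g^{1/8},
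\end{align*}
where the second step is H\"older's inequality in an eigenbasis of $\R_d$. We now sum over $g$ and apply H\"older's inequality again. Since $\sum_g\|\Psi_g\|^2\le1$,
\begin{equation}\label{eq:holder}
p^8\le\sum_g\rho(d(g))^8a_g=\sum_d\rho(d)^8\sum_{g:\,d(g)=d}a_g .
\end{equation}

The measurement projections act on $\mathcal{H}$, so they commute with $\R_d$. Hence the inner sum in \eqref{eq:holder} is at most $\langle\Psi,\R_d^{-8}\Psi\rangle$. By Lemma \ref{lem:induction} and \eqref{eq:norm}, this is at most $\exp(64t\sqrt{k/n})$ for every $d$.

The remaining sum over shapes splits over the gaps:
\[
\sum_d\rho(d)^8\le3^8\Bigl(\sum_{\ell\ge1}\frac{2^8}{(\mu\ell)^2}\Bigr)^{k}\le3^8\Bigl(\frac{2^9}{\gamma^2}\Bigr)^{k}\le3^8e^{-16k}.
\]
Therefore $p\le3\exp(8t\sqrt{k/n}-2k)$. The lemma follows from $8t\sqrt{k/n}\le32t^2/n+k/2$.
\end{proof}

We now allow the starting state to depend on the input. Let $m=\lfloor N/(4b)\rfloor$, and call the cells numbered $2,4,\dots,2m$ \emph{marked}. They lie in $[1,N/2]$. Given a set $Y$ of printed pairs, keep the lexicographically first pair whose value lies in each marked cell, if there is one. Listed by value, the kept pairs form a guess $g(Y)$. Let $\score(x,Y)$ be the length of $g(Y)$ if it is correct for $x$, and $0$ otherwise.

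\medskip
\begin{corollary}\label{cor:bottleneck}
Let an algorithm start from a register $\Sigma$ that is arbitrarily correlated with $X$, make at most $t$ queries to $X$, and print a set $Y$. Then
\[
\E[\score(X,Y)]\le I(X;\Sigma)+32t^2/n+2 .
\]
\end{corollary}

\begin{proof}
Let $P$ be the distribution of $(X,Y)$. Let $Q$ be its distribution when $\Sigma$ is replaced by a register that has the same marginal state but is independent of $X$. One and the same channel maps $(X,\Sigma)$ to $(X,Y)$ in both cases, so $\KL(P\|Q)\le I(X;\Sigma)$.

Under $Q$, Lemma \ref{lem:guess} applies to the algorithm that outputs $g(Y)$. It gives
\[
\E_Q[e^{\score}]\le1+3e^{32t^2/n}\sum_{k\ge1}e^{-k/2}\le e^{32t^2/n+2}.
\]
The claim now follows from \eqref{eq:DV}.
\end{proof}

\subsection{Application to Sorting}

Call $X$ \emph{typical} if it is balanced and at least $m/2$ marked cells contain an entry of $X$. By Hoeffding's inequality, $X$ is unbalanced with probability at most $e^{-n/8}$. A fixed collection of at least $m/2$ marked cells is empty with probability at most $e^{-\gamma m/2}$. So $X$ is atypical with probability at most $e^{-n/8}+2^me^{-\gamma m/2}$. For large $n$ we have $m\ge n/(8\gamma)$, and this probability is below $\delta/2$.

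Thus, with probability at least $\delta/2$, the input is typical, has distinct entries, and is sorted by $\mathcal{A}$. In that case every printed pair $(r,v)$ satisfies $|\{j:X_j\le v\}|=r$, and every occupied marked cell contains a printed value. Hence, however we cut the run of $\mathcal{A}$ into segments, the scores of the sets printed by the segments add up to at least $m/2$. Their expected sum is at least $\delta m/4$.

Let $\Lambda=\sum_{i=0}^{T-1}(1+I(X;\Sigma_i))$ and let $t\ge1$ be an integer. Pick $a\in\{0,\dots,t-1\}$ uniformly, and cut the run at each $\Sigma_i$ with $0\le i<T$ and $i\equiv a\pmod t$. Every segment makes at most $t$ queries, and we apply Corollary \ref{cor:bottleneck} to each of them. The first segment inherits no memory and makes at most $\min\{t,T\}$ queries, so its expected score is at most $32tT/n+2$. Each $\Sigma_i$ starts a segment with probability $1/t$. Therefore
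\begin{align*}
\frac{\delta m}{4}&\le\frac{32tT}{n}+2+\frac1t\sum_{i=0}^{T-1}\Bigl(I(X;\Sigma_i)+\frac{32t^2}{n}+2\Bigr)\\
&\le\frac{64tT}{n}+\frac{2\Lambda}{t}+2 .
\end{align*}
Take $t=\lceil\sqrt{n\Lambda/T}\rceil$, which is at most $2\sqrt{n\Lambda/T}$ because $\Lambda\ge T$. We obtain
\[
\delta m/4\le130\sqrt{T\Lambda/n}+2 .
\]
Since $\delta\ge n^{-1/2}$ and $m\ge n/(8\gamma)$, the left side is at least $4$ for large $n$. Hence $\sqrt{T\Lambda/n}\ge\delta n/(8320\gamma)$, which proves Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:tight}}

The algorithm prints the entries in increasing order, in rounds of about $k$ entries. Each round uses $O(k)$ qubits and $O(\sqrt{nk})$ queries. We take $k$ to be a small constant fraction of $S$, so that $\log^4n\le k\le n/\log^2n$. The difficulty is that storing $k$ entries takes about $k\log n$ bits. We avoid this by storing their positions only approximately, in a tournament tree that follows an idea of Pagter and Rauhe \cite{PR98}.

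We use the following subroutines, where membership in the set $A$ can be tested with $O(1)$ queries.
\begin{itemize}
\item If $A$ is a non-empty subset of $L$ given positions, quantum search finds an element of $A$ with $O(\sqrt{L/|A|})$ expected queries \cite{BBHT98}.
\item Consequently, all of $A$ can be listed with $O(\sqrt{L|A|}+\sqrt{L}\log n)$ expected queries. We exclude the elements already found, and stop when $O(\log n)$ searches of length $O(\sqrt L)$ fail in a row.
\item For $A\subseteq[n]$, approximate counting \cite{BHMT02} gives a test with $O(\sqrt n\log n)$ queries that accepts if $|A|\le k$ and rejects if $|A|\ge2k$.
\end{itemize}
They need $O(\log n)$ qubits beyond the list itself. The last two err with probability $n^{-c'}$, for a constant $c'$ as large as we wish. We may therefore analyze the algorithm as if they never err.

Give position $j$ the \emph{key} $n(x_j-1)+j$, so that the keys are distinct. At the start of a round, all keys up to some $u_0$ have been printed. The round has three steps.

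\Para{Choosing the entries.} We choose $u>u_0$, and call a position \emph{active} if its key lies in $(u_0,u]$. If the counting test accepts the active set for $u=nN$, we take this value, and the round is the last one. Otherwise, binary search finds a value $u$ such that the test accepts $u$ and rejects $u+1$. Then there are at least $k$ active positions. In both cases there are fewer than $2k$. This step costs $O(\sqrt n\log^2n)=O(\sqrt{nk})$ queries.

\Para{Locating the entries.} Pad the positions with inactive ones so that they form the field with $2^\nu$ elements, where $n\le 2^\nu<2n$. Relabel them by multiplying by a uniformly random non-zero field element. Two distinct positions then agree on their first $\ell$ bits with probability at most $2^{-\ell}$.

The \emph{home} of an active position $j$ is the largest dyadic interval of labels that contains $j$ and no other active position. Let $L_j$ be its length. The homes are disjoint, so
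\begin{equation}\label{eq:homes}
\sum_j\sqrt{L_j}\le\sqrt{2k\cdot2n}.
\end{equation}
The homes are leaves of a binary trie, whose inner nodes are the prefixes shared by at least two active positions. The expected number of inner nodes is at most $\sum_\ell\min\{2^\ell,4k^22^{-\ell}\}=O(k)$, and the trie can be stored in depth-first order with $O(1)$ bits per node.

To build it, we split the labels into $B=\Theta(\log^2n)$ equal dyadic intervals, and list the active positions of one interval at a time, from left to right. A home is determined by the position and its two active neighbors. So we can extend the trie as we go, and discard each list apart from its last two elements. By the Cauchy--Schwarz inequality, the expected cost is $O(\sqrt{nk}+\sqrt{nB}\log n)=O(\sqrt{nk})$.

The expected number of pairs of active positions that share one of the $B$ intervals is $O(k^2/\log^2n)$. By Markov's inequality, with probability at least $1/2$ every list has $O(k/\log n)$ elements and the trie has $O(k)$ nodes, so that everything fits in $O(k)$ bits. If these limits are exceeded, we repeat the step with a new relabeling.

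\Para{Printing the entries.} Build a complete binary tree with fewer than $4k$ leaves, one for each home and the rest empty. The \emph{winner} of a node is the active position below it that has the smallest unprinted key, if there is one. A node of height $h$ stores the leaf of its winner $j$ using $h+1$ bits. It also stores the next $4h$ bits of the label of $j$ after those that specify its home, or all remaining bits if there are fewer. The tree takes $\sum_hO(k2^{-h}(h+1))=O(k)$ bits.

These bits confine $j$ to an interval of length $\max\{1,L_j/16^h\}$ that contains no other active position. So we can \emph{retrieve} $j$ and its key from the node with $O(1+\sqrt{L_j}/4^h)$ expected queries. To compute a node, we retrieve the winners of its two children and compare their keys.

We first compute all nodes from the bottom up. Then we repeatedly retrieve the winner of the root, print its value with the next rank, mark its leaf as empty, and recompute the ancestors of this leaf from the bottom up. A non-root node of height $h$ is consulted once initially, and once for each entry printed from below its parent. This makes at most $2^{h+1}+1$ times. Each position is also retrieved once from the root. There are $O(k\log k)$ retrievals in all, so by \eqref{eq:homes} their expected cost is
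\[
O\Bigl(k\log k+\sum_j\sum_{h\ge0}\frac{2^h\sqrt{L_j}}{4^h}\Bigr)=O(\sqrt{nk}),
\]
where we used $k\le n/\log^2n$.

\medskip
There are at most $n/k+1$ rounds, so the expected total number of queries is $O(n^{3/2}/\sqrt k)$. We stop the algorithm after ten times this bound. By Markov's inequality it fails with probability at most $1/10+o(1)$, which proves Theorem \ref{thm:tight}.

\section{Proofs of the Auxiliary Facts}\label{sec:facts}

We begin with $R_w$. By \eqref{eq:R}, its $(y,z)$ entry for $y\ne z$ is $(w(y)+w(z))/N$. Its diagonal entries are non-negative and its rows sum to $1$, so it is symmetric and stochastic. Let $E$ be the projection onto the constants and $W$ be multiplication by $w$. Since $EWE=\overline{w}E$, expanding the product shows that
\[
I-R_w=(I-E)(W+\overline{w}I)(I-E).
\]
The middle factor has spectrum in $[0,1/8]$. Hence $R_w$ has spectrum in $[7/8,1]$.

Next, let $(A_0,\dots,A_k)$ be multinomial with $n'\ge1$ trials and positive probabilities $p_0,\dots,p_k$. We claim that for all integers $a_1,\dots,a_k$,
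\begin{equation}\label{eq:multi}
\Pr[A_1=a_1,\dots,A_k=a_k]\le\frac{e}{\sqrt{p_0}}\prod_{i=1}^k\frac{1}{\sqrt{n'p_i}} .
\end{equation}
Put $a_0=n'-\sum_{i\ge1}a_i$, and let $\Poi_\lambda$ be the Poisson mass function with mean $\lambda$. A multinomial vector is a vector of independent Poisson variables conditioned on their sum. So the probability equals
\[
\frac{\prod_{i=0}^k\Poi_{n'p_i}(a_i)}{\Poi_{n'}(n')} .
\]
By Stirling's bound, the denominator is at least $1/(e\sqrt{n'})$. For the numerator, Fourier inversion and the inequality $1-\cos\theta\ge2\theta^2/\pi^2$ on $[-\pi,\pi]$ give
\[
\Poi_\lambda(a)\le\frac1{2\pi}\int_{-\pi}^{\pi}e^{-\lambda(1-\cos\theta)}\,d\theta\le\sqrt{\frac{\pi}{8\lambda}}\le\frac1{\sqrt\lambda}.
\]
Together these bounds give \eqref{eq:multi}.

\end{document}
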